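\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Tate}{\mathrm{T}^1}
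\newcommand{\red}{\mathrm{red}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{A Lefschetz theorem for Brauer groups and the Tate conjecture for divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how Brauer classes on a smooth projective variety $Y$ of dimension at least three in characteristic $p$ restrict to a closed subset $Z$. Here $Z$ is the complement of an affine open set, or a set-theoretic complete intersection of dimension at least two, with arbitrary singularities. We obtain three results: (\textbf{A}) an algebraization criterion for splittings of Azumaya algebras near $Z$, which is uniform in the algebra; (\textbf{B}) a Lefschetz theorem, saying that the kernel of $\Br(Y)\to\Br(Z)$ has finite prime-to-$p$ part and no divisible part; and (\textbf{C}) a proof that, over a finitely generated field, the Tate conjecture for divisors passes from the components of $Z$ to $Y$. In particular, a threefold satisfies this conjecture once a single hyperplane section does, however special that section is.
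\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Brauer group of a smooth projective variety records the part of $H^2$ that is not explained by divisors. Over the complex numbers its behavior under restriction is governed by the Lefschetz $(1,1)$-theorem, which describes the divisor classes inside a rational vector space. In characteristic $p$ there is no such vector space, and a $\bQ_l$-linear relation between cohomology classes has no evident reason to come from a rational one. What one has in exchange is Frobenius, which spreads an object on a subvariety over very thick neighborhoods of it.

In this paper we use this feature to prove the Lefschetz hyperplane theorem for Brauer groups in the critical case, where the subvariety is a surface. The motivation comes from the Tate conjecture for divisors. We begin by stating the conjecture and the questions that concern us.

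Let $k$ be a finitely generated field of characteristic $p$, and fix a prime $l\neq p$. Any finite collection of $\kb$-varieties and morphisms descends to a finite extension of $k$, so small open subgroups of $\Aut(\kb/k)$ act on their cohomology. We write $\Br(X)=H^2_{\text{\'et}}(X,\bG_m)$ for every scheme $X$.

\begin{conj}[Tate conjecture for divisors, $\Tate$]
Let $X$ be a smooth projective variety over $\kb$. Every class in $H^2(X,\bQ_l(1))$ that is fixed by an open subgroup of $\Aut(\kb/k)$ lies in $\NS(X)\otimes\bQ_l$.
\end{conj}

We say that a possibly singular projective variety satisfies $\Tate$ if it is dominated by a smooth projective variety that does.

\begin{defn}\label{def:lef}
Let $Y$ be a smooth connected projective variety of dimension $d\geq 3$ over an algebraically closed field. A closed subset $Z\subseteq Y$, with its reduced structure, is called a \textbf{Lefschetz subset} if one of the following holds:
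\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $Y\setminus Z$ is nonempty and affine;
\item\label{L2} $Z$ has codimension $c$, where $1\leq c\leq d-2$, and is the common zero set of $c$ sections of an ample line bundle.
\end{enumerate}
We put $\Br(Y,Z)=\ker(\Br(Y)\to\Br(Z))$.
\end{defn}

\begin{question}\label{q:Br}
Is the restriction of Brauer classes to a Lefschetz subset injective, up to a finite group and up to $p$-torsion?
\end{question}
\begin{question}\label{q:Tate}
If the components of one Lefschetz subset of $Y$ satisfy $\Tate$, does $Y$ satisfy $\Tate$?
\end{question}

For a smooth ample divisor $Z$ of dimension at least three, both questions are answered by the weak Lefschetz theorem together with Grothendieck's theorem that $Y$ and $Z$ have the same Picard group up to $p$-torsion \cite{SGA2}. The difficulty appears when $\dim Z=2$. Then $Z$ may carry many new curves, and one has to rule out that a $\bQ_l$-linear combination of them extends to a transcendental class on $Y$.

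The closest earlier results are the following. De Jong \cite{dJ} and Morrow \cite[Theorem 4.3]{Mor} proved that $\Tate$ for \emph{all} surfaces over finite fields implies $\Tate$ in every dimension, and Ambrosi \cite{Amb} extended this reduction to finitely generated fields. In these theorems one is free to choose the surface. Morrow also proved a variational Tate conjecture for divisors \cite[Theorem 1.4]{Mor}, which treats a crystalline class whose restriction to a smooth fiber is a \emph{rational} combination of divisors. Lazda and P\'al \cite{LP} extended the local form of that theorem to semistable fibers, and showed that over a formal base it becomes false with $\bQ_p$-coefficients. To our knowledge, the literature does not answer Questions~\ref{q:Br} and \ref{q:Tate} for a prescribed surface $Z$. We answer both affirmatively.

\subsection{Main results}
The results are of three kinds:
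\begin{enumerate}[label=(\alph*)]
\item an algebraization criterion, valid in every characteristic: Theorem~\ref{demo:alg};
\item the Lefschetz theorem for Brauer groups: Theorem~\ref{demo:Br} and Corollary~\ref{demo:ladic};
\item applications to the Tate conjecture: Theorem~\ref{demo:Tate} and Corollary~\ref{demo:examples}.
\end{enumerate}

\subsubsection{Algebraization}
Let $x_1,\dots,x_{d-2}$ be sections of a very ample line bundle on $Y$ whose common zero set $Z$ is a surface, and let $Z_n$ be the subscheme defined by $x_1^n,\dots,x_{d-2}^n$. A \textbf{splitting} of an Azumaya algebra $\cA$ is a vector bundle $V$ with an isomorphism $\cA\simeq\sEnd(V)$. The \textbf{slope} of a vector bundle $V$ on $Z$ or on $Z_n$ is the numerical class
\[
\mu(V)=\frac{[\det V|_Z]}{\rk V}\in N^1(Z)_\bR .
\]
We measure slopes with a fixed norm, specified in Notation~\ref{not:setup}.

\begin{theorem}[$=$ Theorem~\ref{thm:alg}]\label{demo:alg}
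There is an $\epsilon>0$, depending only on $Y$ and the $x_i$, with the following property. Let $\cA$ be an Azumaya algebra on $Y$. If for infinitely many $n$ the algebra $\cA|_{Z_n}$ has a splitting $V$ with $\|\mu(V)\|\leq\epsilon n$, then the Brauer class of $\cA$ is zero.
\end{theorem}

Grothendieck's effective Lefschetz condition \cite[Expos\'e XII]{SGA2} concerns a compatible system of bundles on the $Z_n$, for which the slope is constant. Here the splittings need not be compatible and their slopes may grow linearly. It is essential for us that $\epsilon$ does not depend on $\cA$.

\subsubsection{Brauer groups}
An abelian group $D$ is called $p$-divisible if $pD=D$. This includes all torsion groups without $p$-torsion.

\begin{theorem}[$=$ Theorem~\ref{thm:Br}]\label{demo:Br}
Let $Z\subseteq Y$ be a Lefschetz subset over an algebraically closed field of characteristic $p$. Then every $p$-divisible subgroup of $\Br(Y,Z)$ is finite. In particular, the prime-to-$p$ part of $\Br(Y,Z)$ is finite, and $\Br(Y,Z)$ has no nonzero divisible subgroup.
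\end{theorem}

The dimension bound in Definition~\ref{def:lef} cannot be lowered, since curves have trivial Brauer group. In cohomological terms the theorem gives the following.

\begin{corollary}[$=$ Corollary~\ref{cor:ladic}]\label{demo:ladic}
A class in $H^2(Y,\bQ_l(1))$ is a $\bQ_l$-linear combination of Chern classes of line bundles if and only if its restriction to $Z$ is. For all but finitely many $l$, the same holds for $H^2(Y,\mu_l)$ and $\bF_l$-linear combinations.
\end{corollary}

\subsubsection{The Tate conjecture}
\begin{theorem}[$=$ Theorem~\ref{thm:Tate}]\label{demo:Tate}
Let $Z\subseteq Y$ be a Lefschetz subset over $\kb$. If every irreducible component of $Z$ satisfies $\Tate$, then so does $Y$.
\end{theorem}

This does not prove $\Tate$ in general, because the case of surfaces remains an input. The gain is that $Z$ may now be chosen as degenerate as one likes, so that its components become accessible. Here are two instances.

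\begin{corollary}[$\subseteq$ Corollary~\ref{cor:curves}+Corollary~\ref{cor:EO}]\label{demo:examples}
The following hold.
\begin{enumerate}
\item Let $Y\to B$ be a flat morphism with a section, from a smooth projective threefold to a smooth projective rational surface. Let $C\subseteq B$ be a curve with affine complement. Suppose that the fibers are irreducible outside $C$, and that the components of the preimage of $C$ are dominated by products of curves. Then $Y$ satisfies $\Tate$.
\item A projective Shimura variety of Hodge type of dimension at least three, reduced modulo an odd prime of hyperspecial level, satisfies $\Tate$ if its two-dimensional Ekedahl--Oort strata do.
\end{enumerate}
\end{corollary}

\subsection{The slope of a Brauer class}
Theorem~\ref{demo:Br} is deduced from Theorem~\ref{demo:alg} by a compactness argument. A class $\beta\in\Br(Y,Z)$ has a splitting on $Z$, and the slope of this splitting is well defined in the compact torus
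\[
\bT=N^1(Z)_\bR\big/\big(N^1(Z)+N^1(Y)_\bR\big).
\]
Let $q$ be a power of $p$. Pulling back by the $q$-power Frobenius turns a splitting of $\beta$ on $Z$ into a splitting of $q\beta$ on $Z_n$, with $n$ proportional to $q$, and multiplies the slope by $q$. Hence a class $\alpha$ vanishes if, for infinitely many $q$, it can be written as $q\beta$ with the slope of $\beta$ close to $0$ in $\bT$. In an infinite $p$-divisible group, the pigeonhole principle produces a nonzero $\alpha$ of this kind.

To prove Theorem~\ref{demo:alg}, we count sections. The obstructions to lifting sections of $V(m)$ through the layers of $Z_n$ are concentrated in about $\|\mu(V)\|$ consecutive degrees. If the slope is small, both $V(m)$ and $V^\vee(m)$ therefore have sections for $m$ close to $n/5$. Their product is an element of rank one in $\cA(2m)$. Its degree is so much smaller than $n$ that both the element and the quadratic identity expressing its rank extend from $Z_n$ to $Y$.

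The passage from a reduced scheme to its thickenings by Frobenius is familiar from the work of Keel \cite{Keel} and from the Lefschetz theorem for local Picard groups of Bhatt and de Jong \cite{BdJ}. The strategy of deriving a contradiction from a sequence of Brauer classes of growing order goes back to Artin and Swinnerton-Dyer \cite{ASD}; see also \cite{LMS}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the facts about Brauer groups and the cohomological estimates that we need. The results of kinds (a), (b) and (c) are proved in Sections~\ref{sec:alg}, \ref{sec:Br} and \ref{sec:Tate}, respectively.

\section{Preliminaries}\label{sec:prelim}
\subsection{Azumaya algebras}\label{sub:az}
We use the following standard facts; see \cite[Chapters 3--5]{CTS}.
\begin{enumerate}
\item If $X$ is regular and integral, then $\Br(X)$ is a torsion group and injects into the Brauer group of the function field. If $X$ is moreover projective over a field, every class is represented by an Azumaya algebra (Gabber).
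\item An Azumaya algebra has a splitting if and only if its class is zero. Two splittings differ by tensoring with a line bundle.
\item Two Azumaya algebras $\cA,\cA'$ have the same class if and only if $\cA\otimes\sEnd(W)\simeq\cA'\otimes\sEnd(W')$ for some vector bundles $W,W'$ of positive rank. If $V'$ splits $\cA\otimes\sEnd(W)$, then $V=\sHom_{\sEnd(W)}(W,V')$ splits $\cA$, and $V\otimes W\simeq V'$.
\item In characteristic $p$, the absolute Frobenius acts on $\Br(X)$ as multiplication by $p$. Indeed, it acts trivially on the \'etale site and as the $p$-th power on $\bG_m$.
\item A proper scheme of dimension at most one over an algebraically closed field has trivial Brauer group.
\end{enumerate}

\subsection{Brauer groups and Tate classes}\label{sub:tatelines}
Let $M$ be a discrete module over an open subgroup of $\Aut(\kb/k)$. A \textbf{Tate line} in $M$ is a homomorphism $\bQ_l/\bZ_l\to M$ whose image is fixed pointwise by an open subgroup. The property of having no nonzero Tate line is stable under extensions. It holds for finitely generated groups and for groups of finite exponent.

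For a smooth projective $\kb$-variety $X$, the Kummer sequence gives
\[
0\to\NS(X)\otimes\bZ_l\to H^2(X,\bZ_l(1))\to\Hom(\bQ_l/\bZ_l,\Br(X))\to0 .
\]
After tensoring with $\bQ_l$, this splits equivariantly for an open subgroup: pair with finitely many curves spanning the dual of $\NS(X)\otimes\bQ$. Thus $X$ satisfies $\Tate$ if and only if $\Br(X)$ has no nonzero Tate line.

\subsection{Thickenings of a complete intersection surface}
\begin{notation}\label{not:setup}
Let $Y$ be a smooth connected projective variety of dimension $d\geq3$ over an algebraically closed field, and let $H=\cO(1)$ be very ample. Put $c=d-2$. Let $x_1,\dots,x_c\in H^0(Y,H)$ have a common zero set $Z$ of dimension $2$.
\begin{enumerate}
\item $Z_n$ is the subscheme defined by $x_1^n,\dots,x_c^n$. Thus $Z=(Z_1)_\red$. The scheme $Z_1$ is Gorenstein, with dualizing line bundle $\omega$.
\item $\eta$ is the generic point of one irreducible component of $Z$.
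\item $N^1(Z)$ is the lattice of line bundles on $Z$ modulo numerical equivalence. For $\xi\in N^1(Z)_\bR$ we put
\[
\|\xi\|=\inf\{t\geq0:\ tH+\xi\text{ and }tH-\xi\text{ are nef}\}.
\]
This is a norm, since the nef cone contains no line and has $H$ in its interior. For a line bundle $L$ on $Z_1$ we write $\|L\|$ for the norm of $L|_Z$.
\end{enumerate}
\end{notation}

\begin{lemma}\label{lm:restrict}
Let $\cG$ be a vector bundle on $Y$. If $n-j$ is large enough in terms of $\cG$, then the restriction $H^0(Y,\cG(j))\to H^0(Z_n,\cG(j))$ is bijective.
\end{lemma}
\begin{proof}
The higher terms in the Koszul resolution of $\cG(j)|_{Z_n}$ are sums of the bundles $\cG(j-in)$, $1\leq i\leq c$. By Serre duality and Serre vanishing, these have no cohomology in degrees less than $d$.
\end{proof}

\begin{lemma}\label{lm:estimate}
There is a constant $C$, depending only on $(Z_1,H)$, with the following property. Let $V_0$ be a vector bundle of rank $r$ on $Z_1$. Then there is a $w_0$ such that, for every line bundle $L$ on $Z_1$ and every integer $w\geq\|L\|+w_0$, the bundle $V_1=V_0\otimes L$ satisfies:
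\begin{enumerate}
\item\label{e1} $H^1(Z_1,V_1(j))=0$ for $|j|\geq w$;
\item\label{e2} $h^1(Z_1,V_1(j))\leq Crw^2$ for $|j|\leq w$;
\item\label{e3} for $j\geq w$, the sections that vanish at $\eta$ form a subspace of codimension at least $r(j-w)^2/2$ in $H^0(Z_1,V_1(j))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $V_0'=V_0^\vee\otimes\omega$ and $V_1'=V_0'\otimes L^{-1}$. Fujita's vanishing theorem \cite{Fuj} holds on any projective scheme, in any characteristic. It gives a $w_1$ such that $V_0\otimes N(w_1)$ and $V_0'\otimes N(w_1)$ have no higher cohomology for every nef line bundle $N$. Take $w_0\geq w_1+2$. Then
\begin{equation}\label{eq:fujita}
H^i(V_1(j))=H^i(V_1'(j))=0\qquad\text{for }i>0\text{ and }j\geq w-2 .
\end{equation}
Since $H^i(V_1(j))$ is dual to $H^{2-i}(V_1'(-j))$, this proves (\ref{e1}).

The function $N\mapsto\chi(V_0\otimes N)$ depends only on the numerical class of $N$. It is a polynomial of degree at most two, with quadratic part $r(N^2\cdot Z_1)/2$; see \cite{Kle}. The same holds for $V_0'$. Only the terms of lower degree depend on more than the rank. So there is a constant $C'$, depending only on $(Z_1,H)$, such that after enlarging $w_0$ we have
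\[
|\chi(V_0\otimes N)|\leq C'rw^2\quad\text{and}\quad|\chi(V_0'\otimes N)|\leq C'rw^2\qquad\text{whenever }\|N\|\leq2w .
\]
Let $|j|\leq w$. A general section of $H$ is a nonzerodivisor on $Z_1$, so (\ref{eq:fujita}) gives
\[
h^0(V_1(j))\leq h^0(V_1(w))=\chi(V_1(w)),\qquad h^2(V_1(j))=h^0(V_1'(-j))\leq\chi(V_1'(w)).
\]
As $h^1=h^0+h^2-\chi$, we obtain (\ref{e2}) with $C=3C'$.

By (\ref{eq:fujita}) and Castelnuovo--Mumford regularity, $V_1(w)$ is globally generated. Choose $r$ sections that form a basis of its fiber at $\eta$. Choose also three sections of $H$ that define a dominant rational map from the component with generic point $\eta$ to $\mathbb{P}^2$. Multiply the former by the monomials of degree $j-w$ in the latter. This gives $r\binom{j-w+2}{2}$ sections whose values at $\eta$ are linearly independent over the ground field, which proves (\ref{e3}).
\end{proof}

\section{Algebraization of splittings}\label{sec:alg}
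We keep Notation~\ref{not:setup}. The characteristic is arbitrary in this section.

\begin{theorem}\label{thm:alg}
There is an $\epsilon>0$, depending only on $Y$ and $x_1,\dots,x_c$, with the following property. Let $\cA$ be an Azumaya algebra on $Y$. Suppose that for infinitely many $n$ there is a splitting $V$ of $\cA|_{Z_n}$ with $\|\mu(V)\|\leq\epsilon n$. Then the class of $\cA$ in $\Br(Y)$ is zero.
\end{theorem}

\subsection{Leading terms}
Order the multi-indices $I\in\{0,\dots,n-1\}^c$ first by total degree $|I|$ and then lexicographically. Let $\fa_I$ (resp.\ $\fa_{>I}$) be the ideal sheaf of $\cO_{Z_n}$ generated by the monomials $x^{J}$ with $J\geq I$ (resp.\ $J>I$). The $x_i$ form a regular sequence, so multiplication by $x^I$ gives an isomorphism
\[
\cO_{Z_1}(-|I|)\xrightarrow{\sim}\fa_I/\fa_{>I}.
\]
Let $V$ be a vector bundle on $Z_n$ and put $V_1=V|_{Z_1}$. A section of $\fa_IV(m)$ thus has a \textbf{leading coefficient} in $H^0(Z_1,V_1(m-|I|))$.

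The order is compatible with addition of multi-indices. Hence, if $|I|+|J|<n$, the tensor product of a section of $\fa_IV(m)$ and a section of $\fa_JV'(m')$ lies in $\fa_{I+J}(V\otimes V')(m+m')$. Its leading coefficient is the tensor product of the two leading coefficients.

\begin{lemma}\label{lm:section}
There is a $\lambda\in(0,1/4]$, depending only on $c$ and $C$, with the following property. Let $V$ be a vector bundle of rank $r$ on $Z_n$. Let $m,w$ be integers with $1\leq w\leq\lambda m$ and $m<n$, and suppose that $V_1$ satisfies the three conclusions of Lemma~\ref{lm:estimate} for $w$. Then for some $I$ with $|I|\leq m/4$, there is a section of $\fa_IV(m)$ whose leading coefficient does not vanish at $\eta$.
\end{lemma}
\begin{proof}
Let $G_I\subseteq H^0(V_1(m-|I|))$ be the space of leading coefficients of sections of $\fa_IV(m)$. There is an exact sequence
\[
0\to H^0(V_1(m-|I|))/G_I\to H^1(\fa_{>I}V(m))\to H^1(\fa_IV(m))\to H^1(V_1(m-|I|)).
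\]
It gives
\[
\codim G_I\leq h^1(\fa_{>I}V(m))-h^1(\fa_IV(m))+h^1(V_1(m-|I|)).
\]
Sum over all $I$. The first two terms telescope to $-h^1(V(m))\leq0$. By Lemma~\ref{lm:estimate}(\ref{e1}), the last term vanishes unless $m-w<|I|<m+w$, and there are at most $2w(2m)^{c-1}$ such $I$. By Lemma~\ref{lm:estimate}(\ref{e2}), it follows that
\begin{equation}\label{eq:upper}
\sum_I\codim G_I\leq2^cC\,r\,w^3m^{c-1}.
\end{equation}

Suppose that the conclusion fails. There are at least $(m/4c)^c$ multi-indices whose entries are all at most $m/4c$. Each of them satisfies $|I|\leq m/4$, so every element of $G_I$ vanishes at $\eta$. Each of them also satisfies $m-|I|-w\geq m/2$. Lemma~\ref{lm:estimate}(\ref{e3}) therefore gives
\begin{equation}\label{eq:lower}
\sum_I\codim G_I\geq\Big(\frac{m}{4c}\Big)^c\cdot\frac{rm^2}{8}.
\end{equation}
The rank $r$ cancels when we compare (\ref{eq:upper}) with (\ref{eq:lower}), and we get $(w/m)^3\geq\big(8(8c)^cC\big)^{-1}$. This is impossible if $\lambda$ is small enough.
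\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}
Put $\epsilon=\lambda/11$. Let $\cA$ have rank $r^2$, and fix a splitting $V_0$ of $\cA|_{Z_1}$. Let $V$ be a splitting on $Z_n$ with $\|\mu(V)\|\leq\epsilon n$, where $n$ is sufficiently large in terms of $\cA$ and $V_0$. Set
\[
m=\lfloor n/5\rfloor,\qquad w=\lceil2\epsilon n\rceil .
\]
Then $w\leq\lambda m$. By \S\ref{sub:az}(2) we have $V|_{Z_1}\simeq V_0\otimes L$ for a line bundle $L$, and
\[
\|L\|\leq\epsilon n+\|\mu(V_0)\|.
\]
So Lemma~\ref{lm:estimate} applies, with this $w$, to both $V_0\otimes L$ and $V_0^\vee\otimes L^{-1}$. Lemma~\ref{lm:section} gives sections
\[
s\in H^0(Z_n,\fa_IV(m)),\qquad t\in H^0(Z_n,\fa_JV^\vee(m)),\qquad|I|,|J|\leq m/4,
\]
whose leading coefficients do not vanish at $\eta$. The leading coefficient of
\[
s\otimes t\in H^0(Z_n,\sEnd(V)(2m))=H^0(Z_n,\cA(2m))
\]
does not vanish at $\eta$ either, so $s\otimes t\neq0$. By Lemma~\ref{lm:restrict}, it is the restriction of a nonzero section $a\in H^0(Y,\cA(2m))$.

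Let $\Trd:\cA\to\cO_Y$ be the reduced trace. Consider the $\cO_Y$-linear map
\[
\Phi:\cA\to\cA(4m),\qquad b\mapsto aba-\Trd(ab)\,a .
\]
On $Z_n$, both terms are equal to $t(bs)\cdot s\otimes t$, so $\Phi|_{Z_n}=0$. Since $n-4m\geq n/5$, Lemma~\ref{lm:restrict} for the bundle $\sHom_{\cO_Y}(\cA,\cA)$ shows that $\Phi=0$.

Let $A$ be the central simple algebra obtained from $\cA$ at the generic point of $Y$, and trivialize $H$ there. We have found $a\neq0$ in $A$ such that $aAa$ has dimension at most one. For a matrix of rank $\rho$, the corresponding dimension is $\rho^2$. So $a$ has rank one over a splitting field, and the left ideal $Aa$ has dimension $r$. A central simple algebra of dimension $r^2$ with a module of dimension $r$ is split. We conclude by \S\ref{sub:az}(1). \qed

\section{Proof of the Lefschetz theorem}\label{sec:Br}
In this section the ground field is algebraically closed of characteristic $p$.

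\begin{theorem}\label{thm:Br}
Let $Z\subseteq Y$ be a Lefschetz subset. Then every $p$-divisible subgroup $D\subseteq\Br(Y,Z)$ is finite.
\end{theorem}

In \S\ref{sub:slope} and \S\ref{sub:frob} we work in the situation of Notation~\ref{not:setup}.

\subsection{The slope homomorphism}\label{sub:slope}
\begin{construction}
Let $\Lambda\subseteq N^1(Z)$ be the image of $\Pic(Y)$. Its real span $\Lambda_\bR$ is a rational subspace, so
\[
\bT=N^1(Z)_\bR/(N^1(Z)+\Lambda_\bR)
\]
is a compact torus. We write $\|\cdot\|$ for the distance to $0$ in the quotient metric. Given $\beta\in\Br(Y,Z)$, choose an Azumaya algebra $\cB$ of class $\beta$ and a splitting $V$ of $\cB|_Z$. Define $\theta(\beta)\in\bT$ to be the image of $\mu(V)$.
\end{construction}

\begin{lemma}
The map $\theta:\Br(Y,Z)\to\bT$ is a well-defined homomorphism.
\end{lemma}
\begin{proof}
Slopes are additive under tensor products. By \S\ref{sub:az}(2), changing the splitting changes $\mu(V)$ by an element of $N^1(Z)$. Replacing $\cB$ by $\cB\otimes\sEnd(W)$ and $V$ by $V\otimes W|_Z$ changes it by $\mu(W|_Z)\in\Lambda_\bR$. So $\theta$ is well defined by \S\ref{sub:az}(3). It is additive because the tensor product of two splittings splits the tensor product of the algebras.
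\end{proof}

\subsection{Spreading by Frobenius}\label{sub:frob}
\begin{proposition}\label{prop:small}
There is a $\delta>0$ with the following property. Let $\alpha\in\Br(Y)$. Suppose that for infinitely many powers $q$ of $p$ we can write $\alpha=q\beta$ with $\beta\in\Br(Y,Z)$ and $\|\theta(\beta)\|<\delta$. Then $\alpha=0$.
\end{proposition}
\begin{proof}
Choose a power $e$ of $p$ such that the $e$-th power of every local section of the ideal of $Z$ lies in the ideal of $Z_1$. Put $\delta=\epsilon/2e$, with $\epsilon$ as in Theorem~\ref{thm:alg}. Fix an Azumaya algebra $\cA$ of class $\alpha$.

Let $q\geq e$ and $\beta$ be as in the statement, and put $n=q/e$. Let $F_q$ denote the absolute $q$-power Frobenius. The $q$-th power of a local section of the ideal of $Z$ lies in $(x_1^n,\dots,x_c^n)$. Hence the restriction of $F_q:Y\to Y$ to $Z_n$ factors through a morphism
\[
f:Z_n\to Z,
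\]
and $f|_Z$ is the $q$-power Frobenius of $Z$.

Let $\cB$ represent $\beta$, and let $U$ be a splitting of $\cB|_Z$. After twisting by a line bundle on $Z$, we may assume that $\mu(U)$ lies within distance $\delta$ of $\Lambda_\bR$. The bundle $f^*U$ splits $(F_q^*\cB)|_{Z_n}$ and has slope $q\mu(U)$. By \S\ref{sub:az}(4), the class of $F_q^*\cB$ is $\alpha$. So there are vector bundles $W,W'$ on $Y$ with
\[
\cA\otimes\sEnd(W)\simeq F_q^*\cB\otimes\sEnd(W').
\]
By \S\ref{sub:az}(3), there is a splitting $V$ of $\cA|_{Z_n}$ with $V\otimes W\simeq f^*U\otimes W'$. Thus $\mu(V)\equiv q\mu(U)$ modulo $\Lambda_\bR$. After twisting $V$ by a line bundle from $Y$, we get
\[
\|\mu(V)\|\leq\delta q+R=\epsilon n/2+R,
\]
where $R$ is the covering radius of $\Lambda$ in $\Lambda_\bR$. The right hand side is at most $\epsilon n$ for large $q$. So $\alpha=0$ by Theorem~\ref{thm:alg}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Br}}
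\subsubsection{The case \ref{L2}}\label{subsub:L2}
We may raise the defining sections to a power, so that the line bundle becomes very ample. We may also cut $Z$ by further general sections, since this only enlarges $\Br(Y,Z)$. Thus we are in the situation of Notation~\ref{not:setup}.

Cover $\bT$ by finitely many sets of diameter less than $\delta$, say $M$ of them. We claim that $\#D\leq M$. Let $\alpha_0,\dots,\alpha_M\in D$. For each power $q$ of $p$, choose $\beta_{i,q}\in D$ with $q\beta_{i,q}=\alpha_i$. Then there are indices $i\neq j$ with
\[
\|\theta(\beta_{i,q}-\beta_{j,q})\|<\delta .
\]
Some pair $(i,j)$ occurs for infinitely many $q$. For this pair, Proposition~\ref{prop:small} gives $\alpha_i=\alpha_j$. This proves the claim.

\subsubsection{The case \ref{L1} for threefolds}\label{subsub:L1three}
Let $Y^\circ=Y\setminus Z$. By Goodman's theorem \cite[Theorem 1]{Goo}, there is an ideal sheaf $\mathscr{I}$, trivial on $Y^\circ$, whose blow-up $Y^\flat$ carries an effective ample Cartier divisor $A$ with support $Y^\flat\setminus Y^\circ$. By principalization on smooth threefolds \cite[Proposition 4.4]{CP}, there is a sequence of blow-ups $Y'\to Y$, with smooth centers lying over $Z$, that makes $\mathscr{I}$ invertible. It factors through a morphism $g:Y'\to Y^\flat$.

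There is a divisor $E$ supported on $Z'=Y'\setminus Y^\circ$ such that $-E$ is relatively ample over $Y$, and hence over $Y^\flat$. For large $N$, the divisor $Ng^*A-E$ is ample and effective with support $Z'$. So $Z'\subseteq Y'$ satisfies \ref{L2}. Pullback embeds $\Br(Y,Z)$ into $\Br(Y',Z')$ by \S\ref{sub:az}(1), and we conclude by \S\ref{subsub:L2}.

\subsubsection{The case \ref{L1} in general}
Let $d\geq4$, and let $Y_3\subseteq Y$ be a general complete intersection threefold. Then $Z\cap Y_3$ satisfies \ref{L1} in $Y_3$. By \S\ref{subsub:L1three}, the image of $D$ in $\Br(Y_3)$ is finite. Being $p$-divisible, this image has no $p$-torsion. So the kernel $D\cap\Br(Y,Y_3)$ is again $p$-divisible. It is finite because $Y_3\subseteq Y$ satisfies \ref{L2}. \qed

\begin{corollary}\label{cor:ladic}
Let $Z\subseteq Y$ be a Lefschetz subset.
\begin{enumerate}
\item For every $l\neq p$, a class in $H^2(Y,\bQ_l(1))$ whose restriction to $Z$ lies in the image of $\Pic(Z)\otimes\bQ_l$ belongs to $\NS(Y)\otimes\bQ_l$.
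\item For all but finitely many $l$, a class in $H^2(Y,\mu_l)$ whose restriction to $Z$ comes from $\Pic(Z)$ comes from $\Pic(Y)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply the Kummer sequence on $Y$ and on $Z$. In (1), a nonzero multiple of the class defines a homomorphism $\bQ_l/\bZ_l\to\Br(Y,Z)$. In (2), the class defines an element of $\Br(Y,Z)[l]$. Both statements follow, since the prime-to-$p$ part of $\Br(Y,Z)$ is finite.
\end{proof}

\section{The Tate conjecture for divisors}\label{sec:Tate}
From now on all varieties are over $\kb$, with $k$ finitely generated over $\bF_p$.

\begin{theorem}\label{thm:Tate}
Let $Z\subseteq Y$ be a Lefschetz subset. If every irreducible component of $Z$ satisfies $\Tate$, then $Y$ satisfies $\Tate$.
\end{theorem}

When $Z$ is smooth, this is immediate from Theorem~\ref{thm:Br} and \S\ref{sub:tatelines}. When $Z$ is singular, a Brauer class can vanish at the generic points of $Z$ without vanishing on $Z$. We first check that this does not happen for Tate lines.

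\subsection{Singular surfaces}
\begin{lemma}\label{lm:coker}
Let $u:P\to P'$ be a homomorphism of commutative group schemes locally of finite type over $\kb$, with finitely generated component groups. Then $\coker(P(\kb)\to P'(\kb))$ has no nonzero Tate line.
\end{lemma}
\begin{proof}
Put $A=P'^{\,0}_\red/u(P^0_\red)$. The cokernel is an extension of a finitely generated group by $A(\kb)/\Gamma$, where $\Gamma$ is finitely generated. The maximal connected unipotent subgroup of $A$ is killed by a power of $p$. Dividing by it, we may assume that $A$ is semiabelian.

Let $\varphi$ be a Tate line in $A(\kb)/\Gamma$. Enlarge $k$ so that $A$ is defined over $k$ with split toric part, $\Gamma\subseteq A(k)$, and the image of $\varphi$ is fixed by $G=\Aut(\kb/k)$. There is an exact sequence
\[
0\to A(k^{\mathrm{perf}})/\Gamma\to(A(\kb)/\Gamma)^G\to\Hom_{\mathrm{cont}}(G,\Gamma).
\]
The last group has finite exponent, and $A(k^{\mathrm{perf}})/A(k)$ is $p$-power torsion. So $\varphi$ takes values in $A(k)/\Gamma$.

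The group $k^\times$ is the product of a finite group and a free abelian group. Together with the Mordell--Weil--N\'eron theorem, this shows that $A(k)$ has a free abelian subgroup of finite index. A finitely generated subgroup of a free abelian group lies in a finitely generated direct summand. Hence the torsion subgroup of $A(k)/\Gamma$ is finite, and $\varphi=0$.
\end{proof}

\begin{proposition}\label{prop:singular}
Let $S$ be a reduced projective scheme of pure dimension two. A Tate line in $\Br(S)$ that vanishes at the generic points of $S$ is zero.
\end{proposition}
\begin{proof}
Let $\nu:S'\to S$ be the normalization and $\pi:S''\to S'$ a resolution of singularities. The Tate line vanishes on $S''$ by \S\ref{sub:az}(1). The Picard scheme of a projective scheme has finitely generated component group. By Lemma~\ref{lm:coker}, it is thus enough to exhibit the kernels of $\nu^*$ and $\pi^*$ on Brauer groups as cokernels of homomorphisms of Picard schemes.

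Let $C\subseteq S$ and $C'\subseteq S'$ be the conductor subschemes. They have dimension at most one, and there is an exact sequence of \'etale sheaves on $S$
\[
1\to\bG_{m,S}\to\nu_*\bG_{m,S'}\times\bG_{m,C}\to\nu_*\bG_{m,C'}\to1 .
\]
As $\Br(C)=0$, we get $\ker\nu^*=\coker(\Pic(S')\oplus\Pic(C)\to\Pic(C'))$.

Since $\pi_*\bG_m=\bG_m$, the Leray spectral sequence gives
\[
\ker\pi^*=\coker\big(\Pic(S'')\to H^0(S',R^1\pi_*\bG_m)\big).
\]
Let $E_i$ be the $i$-th infinitesimal neighborhood of the exceptional curve of $\pi$. The group $H^0(S',R^1\pi_*\bG_m)$ is the product of the Picard groups of the base changes of $S''$ to the henselian local rings at the finitely many points of $\pi(E_1)$. It surjects onto each $\Pic(E_i)$, because the fibers are curves \cite[21.9.12]{EGA}. It injects into $\varprojlim\Pic(E_i)$ by the theorem on formal functions.

The Picard schemes of the $E_i$ are smooth, and the transition maps are surjective with connected kernels. Their dimensions $h^1(E_i,\cO)$ are bounded by the length of $R^1\pi_*\cO$. So the system $\Pic(E_i)$ is eventually constant. For large $i$ we obtain $\ker\pi^*=\coker(\Pic(S'')\to\Pic(E_i))$.
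\end{proof}

\subsection{Proof of Theorem~\ref{thm:Tate}}
Let $\varphi$ be a Tate line in $\Br(Y)$. Let $Z'$ be a component of $Z$, and let $W\to Z'$ be a dominant morphism from a smooth projective variety that satisfies $\Tate$. Then $\varphi|_W=0$. Taking a closed point of the generic fiber, we see that $\varphi$ vanishes over a finite extension of the function field of $Z'$. So at the generic point of $Z'$ it is killed by the degree of this extension. As $\bQ_l/\bZ_l$ is divisible, it vanishes there. By \S\ref{sub:az}(1), $\varphi$ vanishes on the smooth locus of $Z$.

In both cases of Definition~\ref{def:lef}, $Z$ is equidimensional. Let $Y'\subseteq Y$ be the intersection of $\dim Z-2$ general very ample divisors. In case \ref{L2} we take them from a power of the given line bundle. Then $S=(Z\cap Y')_\red$ has pure dimension two, and its generic points lie in the smooth locus of $Z$. By Proposition~\ref{prop:singular}, $\varphi|_S=0$.

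In case \ref{L2}, $S$ is a Lefschetz subset of $Y$, so $\varphi=0$ by Theorem~\ref{thm:Br}. In case \ref{L1}, $Y'$ is a smooth threefold and $Y'\setminus S$ is affine, so Theorem~\ref{thm:Br} gives $\varphi|_{Y'}=0$. If $Y'\neq Y$, a second application of that theorem, to $Y'\subseteq Y$, gives $\varphi=0$. \qed

\subsection{Two applications}
\begin{corollary}\label{cor:curves}
Let $f:Y\to B$ be a flat morphism with a section, from a smooth projective threefold to a smooth projective surface. Let $C\subseteq B$ be a curve such that $B\setminus C$ is affine and the fibers over it are irreducible. If $B$ and the components of $f^{-1}(C)$ satisfy $\Tate$, then so does $Y$. This is the case if $B$ is rational and those components are dominated by products of curves.
\end{corollary}
\begin{proof}
The image $\Sigma$ of the section is a Cartier divisor. Over $B\setminus C$ it has positive degree on each irreducible fiber, so it is relatively ample there. Hence the complement of $\Sigma\cup f^{-1}(C)$ is affine, and Theorem~\ref{thm:Tate} applies. Products of curves satisfy $\Tate$ by the theorems of Tate, Zarhin and Mori on homomorphisms of abelian varieties; see \cite[\S5]{Tat}.
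\end{proof}

\begin{corollary}\label{cor:EO}
Let $p>2$. Let $Y$ be a connected component of the fiber over $\overline{\bF}_p$ of the integral canonical model of a Shimura variety of Hodge type, with neat level that is hyperspecial at $p$. Assume that $Y$ is projective of dimension $d\geq3$. If the closures of the components of its two-dimensional Ekedahl--Oort strata satisfy $\Tate$, then so does $Y$.
\end{corollary}
\begin{proof}
Let $\omega_{\mathrm{Hdg}}$ be the Hodge line bundle, which is ample. The Ekedahl--Oort strata are equidimensional, and the boundary of each is a union of strata of smaller dimension. Goldring and Koskivirta \cite[Corollary I.2.3]{GK} construct, on the reduced closure of each stratum, a section of a positive power of $\omega_{\mathrm{Hdg}}$ whose zero set is exactly the boundary.

Let $\Sigma_j$ be the union of the strata of dimension at most $j$. For a stratum of dimension $j$, a high power of its section extends by zero to $\Sigma_j$. Adding suitable powers gives a section on $\Sigma_j$ with zero set $\Sigma_{j-1}$, and a further power extends to $Y$. Doing this for $j=3,\dots,d$ and equalizing the weights, we obtain $d-2$ sections of a power of $\omega_{\mathrm{Hdg}}$ with common zero set $\Sigma_2$. So $\Sigma_2$ has pure dimension two and satisfies \ref{L2}. Now apply Theorem~\ref{thm:Tate}.
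\end{proof}

\end{document}
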